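\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf k}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\title[Veronese syzygies to first order]{The Ein--Lazarsfeld conjecture on Veronese syzygies holds to first order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
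Ein and Lazarsfeld conjectured exactly where each row begins and ends in the Betti table of the $d^{th}$ Veronese ring of $\PP^n$, and of its Veronese modules. We prove in characteristic zero that, for every $n$, all of these predictions are asymptotically correct as $d\to\infty$, uniformly in the module. Away from a bounded range of twists, the result holds over any commutative ring. The proof rests on two vanishing theorems for products of kernel bundles, obtained by lowering $d$ one step at a time and modifying along a hyperplane.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=\kk[x_0,\ldots,x_n]$ with $\kk$ a field and $n\ge1$. For $d\ge1$ and $b\in\ZZ$, the \emph{Veronese module}
$$
S(b)^{(d)}:=\bigoplus_{j} S_{jd+b}
$$
is a module over the Veronese ring $S^{(d)}$, and hence over the polynomial ring $\Sym(S_d)$. Almousa, Perlman, Pevzner, Reiner and VandeBogert \cite{APPRV} gave a uniform description of its infinite minimal resolution over $S^{(d)}$. Its finite resolution over $\Sym(S_d)$ is far less understood, and we address the first question about it: which of the groups
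$$
K_{p,q}(b;d):=\Tor_p^{\Sym(S_d)}\big(S(b)^{(d)},\kk\big)_{p+q}
$$
are nonzero? Here $p$ indexes the columns of the Betti table and $q$ its rows. The last column is $N:=\binom{d+n}{n}-n-1$. Put
$$
\ell_q(b,d):=\binom{d+q}{q}-\binom{d-b-1}{q}-q,
\qquad
\ell'_q(b,d):=\ell_{n-q}(d-n-1-b,\,d).
$$
For $0\le q\le n$ and $0\le b\le d-q-1$, work of Ein and Lazarsfeld \cite{EL} and of Ein, Erman and Lazarsfeld \cite{EEL} shows that, over any field,
\begin{equation}\label{range}
K_{p,q}(b;d)\ne0\qquad\text{for}\qquad \ell_q(b,d)\le p\le N-\ell'_q(b,d).
\end{equation}
Ein and Lazarsfeld conjectured, in characteristic zero, that $K_{p,q}(b;d)$ vanishes for all other $p$; see \cite[\S7]{EL}. This extends a conjecture of Ottaviani and Paoletti \cite{OP} on the start of row $2$. Our main result confirms the leading term at both ends of every row.

\begin{thm}\label{main}
Fix $n$ and $0<\epsilon<1$. There are constants $d_0$ and $C_0$ such that the following holds whenever $d\ge d_0$, $0\le q\le n$ and $0\le b\le d-q-1$.
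\begin{itemize}
\item[(i)] If $\kk$ has characteristic zero and $K_{p,q}(b;d)\neq0$, then
$$
(1-\epsilon)\,\ell_q(b,d)\ \le\ p\ \le\ N-(1-\epsilon)\,\ell'_q(b,d).
$$
\item[(ii)] If $\kk$ is any commutative ring and $K_{p,q}(b;d)\neq0$, then the first inequality holds provided $b\ge C_0$, and the second holds provided $b\le d-C_0$.
\end{itemize}
\end{thm}

Combining this with \eqref{range} gives the following at once.

\begin{cor}\label{ends}
Fix $n$ and $b\ge0$, and let $d\to\infty$. In characteristic zero, row $q$ begins in column
$$
(1+o(1))\,\frac{b+q+1}{(q-1)!}\,d^{\,q-1}\qquad (2\le q\le n).
$$
In every characteristic, row $q$ ends in column
$$
N-(1+o(1))\,\frac{d^{\,n-q}}{(n-q)!}\qquad (1\le q\le n-1).
$$
\end{cor}

\begin{example}
Theorem~\ref{main} also lets $b$ grow with $d$. If $b/d\to\theta$ with $0<\theta<1$, then over any field row $q\ge1$ begins in column $(1+o(1))\big(1-(1-\theta)^q\big)d^q/q!$.
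\end{example}

The conjecture was known for $q=0$, for $q=n$, for the start of row $1$, and for $n\le2$, by Green's vanishing theorems and duality; see \cite{Green1,Green2,EL}. For $d=2$ the whole resolution is known in characteristic zero \cite{JPW}. Bounds linear in $d$ for the start of row $2$ appear in \cite{Green2,BCR}. The closest earlier work is that of Park \cite{Park}, who found the correct order of growth by proving
\begin{equation}\label{park}
K_{p,q}(b;d)=0\qquad\text{for}\qquad p\le \tfrac1{n!}\,(d^{\,q-1}+b\,d^{\,q-2}),
\end{equation}
when $2\le q\le n+1$ and $d+b\ge0$. For the end of row $1$ with $b=0$, Kemeny \cite{Kemeny} gives a bound with the conjectured leading term; in that one case it is finer than ours.

\begin{example}
Take the Veronese ring of $\PP^4$. By \eqref{park} and duality, row $3$ begins no earlier than about $d^2/24$, and row $2$ ends no later than about $N-d^2/24$. Corollary~\ref{ends} locates these two ends at about $2d^2$ and $N-d^2/2$.
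\end{example}

The same constant governs arbitrary modules. For a graded $S$-module $M$, write $K_{p,q}(M;d):=\Tor_p^{\Sym(S_d)}(\bigoplus_jM_{jd},\kk)_{p+q}$.

\begin{cor}\label{modules}
Let $\kk$ have characteristic zero and $2\le q\le n$. If $M$ is finitely generated in degrees at most $t$, where $t\le q$, then
$$
K_{p,q}(M;d)=0\qquad\text{for}\qquad p\le(1-o(1))\,\frac{q+1-t}{(q-1)!}\,d^{\,q-1}.
$$
\end{cor}

For coordinate rings of projective schemes the constant is $(q+1)/(q-1)!$, and $M=S$ shows that it cannot be raised. This gives the best universal value of the leading coefficient asked about in \cite{EEL}.

We deduce these results from two theorems about the \emph{kernel bundles} $\MM_e:=\ker(S_e\otimes\OO\to\OO(e))$ on $\PP^n$. For real $a\ge0$ and $d>0$, write $a=\sigma d+a_0$ with $\sigma\in\ZZ$ and $0\le a_0<d$, and set
$$
g_q(a,d):=\frac{(\sigma+1)d^{\,q}-(d-a_0)^q}{q!}.
$$
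Set $g_q(a,d):=0$ for $a<0$.

\begin{thm}\label{large}
Fix $n\ge0$, $r\ge1$ and $0<\kappa<1$. There is a constant $C$ such that, over any field, for all $q,d\ge1$ and all integers $d\le d_i\le d+r$,
$$
H^q\Big(\PP^n,\ \bigotimes_{i=1}^r\ext^{k_i}\MM_{d_i}\otimes\OO(b)\Big)=0
\qquad\text{whenever}\qquad \sum_i k_i<\kappa\, g_q(b-C,d).
$$
\end{thm}

\begin{thm}\label{small}
Fix $n\ge0$ and $0<\kappa<1$. There is a constant $\eta>0$ such that, over any field, for all $q\ge1$ and all integers $1\le a\le\eta d$,
$$
H^q\big(\PP^n,\MM_d^{\otimes k}(b)\big)=0
\qquad\text{whenever}\qquad b\ge a-q-1\quad\text{and}\quad k\le\kappa\,\frac{a\,d^{\,q-1}}{(q-1)!}.
$$
\end{thm}

Both proofs use the inclusion $\MM_{d-1}\subset\MM_d$ given by a linear form $x$. This inclusion and induction on $d$ appear in \cite{Kemeny}, and filtering exterior powers to induct on $n$ is central to \cite{Park}. Such filtrations alone lose too much, since their quotients have cohomology that later cancels. We first enlarge the bundle along $\{x=0\}$, by an amount that depends on the step of the filtration, somewhat as in the theory of limit linear series \cite{EH}. After this, a nonzero class must give up enough factors each time the degree drops, and adding up these losses yields the conjectured count.

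Section~\ref{prelim} collects preliminaries, and Section~\ref{modif} develops the modifications. Sections~\ref{sec-large} and~\ref{sec-small} prove Theorems~\ref{large} and~\ref{small}. Section~\ref{sec-main} deduces Theorem~\ref{main} and Corollary~\ref{modules}.

\section{Preliminaries}\label{prelim}

Throughout, $X=\PP^n$ and $z_+=\max(z,0)$. For a complex of sheaves, $H^i$ denotes hypercohomology.

\subsection{Koszul homology}
The group $K_{p,q}(b;d)$ is the middle homology of
\begin{equation}\label{koszul}
\ext^{p+1}S_d\otimes S_{(q-1)d+b}\to\ext^{p}S_d\otimes S_{qd+b}\to\ext^{p-1}S_d\otimes S_{(q+1)d+b}.
\end{equation}
We use two standard facts \cite{Green1,EL}, valid over any field. The first is that for $1\le q\le n$ there is an injection
\begin{equation}\label{inject}
K_{p,q}(b;d)\hookrightarrow H^q\big(X,\ext^{p+q}\MM_d(b)\big).
\end{equation}
It is a composite of connecting maps for twists of $0\to\ext^k\MM_d\to\ext^kS_d\otimes\OO\to\ext^{k-1}\MM_d(d)\to0$. These are injective because line bundles on $X$ have no intermediate cohomology. The second is the duality
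\begin{equation}\label{duality}
K_{p,q}(b;d)^*\cong K_{N-p,\,n-q}(d-n-1-b;\,d),
\end{equation}
which follows by reducing to the Gorenstein ring $S/(x_0^d,\ldots,x_n^d)$.

\subsection{The functions $g_q$}

\begin{lemma}\label{g}
The function $g_q$ is continuous, homogeneous of degree $q$, and nondecreasing in each variable. Moreover:
\begin{itemize}
\item[(a)] For $a\ge0$ one has $g_q(a+d,d)=g_q(a,d)+d^q/q!$ and $g_q(a,d)\ge a\,d^{q-1}/q!$.
\item[(b)] For $0<d'\le d$ one has $g_q(a,d')\ge(d'/d)^q g_q(a,d)$.
\item[(c)] For each $\gamma>0$ there is $\delta>0$ with $g_q((1+\gamma)a,d)\ge(1+\delta)g_q(a,d)$ for all $a,d$.
\item[(d)] For $q\ge2$, $d>1$ and every integer $\rho\ge0$,
$$
g_q(a,d)-g_q(a-\rho,d-1)\le\max\Big(g_{q-1}(a,d),\ \rho\,\frac{d^{\,q-1}}{(q-1)!}\Big).
$$
\end{itemize}
\end{lemma}

\begin{proof}
On the cone $\sigma d<a<(\sigma+1)d$ with $\sigma\geq 0$, put $e=(\sigma+1)d-a$. Then
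$$
\partial_ag_q=\frac{e^{q-1}}{(q-1)!},\qquad
\partial_dg_q=\frac{(\sigma+1)(d^{q-1}-e^{q-1})}{(q-1)!}.
$$
This gives monotonicity, and concavity in $a$ on each period, whence (a). For (b), use $g_q(a,d')\ge g_q(ad'/d,d')$ and homogeneity. For (c), the ratio $g_q((1+\gamma)a,1)/g_q(a,1)$ is continuous and exceeds $1$ on $(0,\infty)$, and it tends to $1+\gamma$ at both ends.

For (d), the derivative of $g_q$ in the direction $(\rho,1)$ is
$$
\frac{(\sigma+1)d^{q-1}+(\rho-\sigma-1)e^{q-1}}{(q-1)!}.
$$
This is at most $g_{q-1}(a,d)$ if $\rho\le\sigma$, and at most $\rho\, d^{q-1}/(q-1)!$ if $\rho\ge\sigma+1$. Integrate from $(a-\rho,d-1)$ to $(a,d)$, using continuity if this segment lies on a wall between cones.
\end{proof}

\subsection{Kernel complexes}
Let $Z\subseteq X$ be a linear subspace, possibly empty. Let $\KK_Z$ be the Koszul resolution of $\OO_Z$, whose term in degree $-j$ is a sum of copies of $\OO(-j)$. The \emph{kernel complex} of \emph{degree} $e$ on $Z$ is the total complex
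$$
E_{Z,e}:=[\,S_e\otimes\OO\to\KK_Z(e)\,],
$$
with $S_e\otimes\OO$ in degree $0$ and the term $\OO(e)$ in degree $1$. It is a complex of vector bundles, quasi-isomorphic to the sheaf $\ker(S_e\otimes\OO\to\OO_Z(e))$. In particular $E_{X,e}\simeq\MM_e$. We call a complex \emph{trivial} if it is quasi-isomorphic to a sum of copies of $\OO$. For example, $E_{\varnothing,e}$ is trivial.

For a complex $A^0\to A^1$ of vector bundles, its $k^{th}$ exterior power has terms $\ext^{k-i}A^0\otimes\Sym^iA^1$. If $A^0\to A^1$ is onto, this complex resolves the $k^{th}$ exterior power of the kernel, in any characteristic.

\begin{definition}
A \emph{product} is a complex $F=\bigotimes_i\ext^{k_i}E_{Z_i,e_i}$ in which either every $Z_i$ equals $X$ (\emph{exterior type}), or every $k_i$ is at most $1$ (\emph{tensor type}). Its \emph{size} is $|F|=\sum_ik_i$, and its \emph{degrees} are the $e_i$.
\end{definition}

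A product has no cohomology sheaves in positive degrees, so $H^i(F(b))=0$ for $i>n$.

\section{Modifications along a hyperplane}\label{modif}

Fix a hyperplane $H=\{x=0\}$ containing none of the nonempty subspaces $Z$ under consideration. Identify $\bar S=S/(x)$ with a subring of $S$, so that $S_e=xS_{e-1}\oplus\bar S_e$.

\subsection{A model for the kernel complex}
For $e\ge1$, consider the complexes
$$
U:=E_{Z,e-1},\qquad V:=\KK_Z(e-1),\qquad W:=[\,\bar S_e\otimes\OO\to\KK_Z(e)\,].
$$
Let $\tilde E_{Z,e}$ be $U\oplus V\oplus W$ with two further components in its differential. The component $V\to U$ is minus the identity onto the copy of $\KK_Z(e-1)$ in $U$. The component $V\to W$ is multiplication by $x$ into $\KK_Z(e)$.

The map $\tilde E_{Z,e}\to E_{Z,e}$ that is multiplication by $x$ on $U$, zero on $V$ and the inclusion on $W$ is a quasi-isomorphism. So we may use $\tilde E$ in place of $E$ in any product, and we do so without comment. We record three facts.
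\begin{itemize}
\item The quotient $Q_{Z,e}:=\tilde E_{Z,e}/U=V\oplus W$ is $[\,\bar S_e\otimes\OO\to\KK_{Z\cap H}(e)\,]$. Up to quasi-isomorphism it is a direct summand of $E_{Z\cap H,e}$.
\item The larger complex $\bar Q:=x^{-1}V\oplus W$ is trivial, since $x^{-1}V\to\KK_Z(e)$ is an isomorphism. For the same reason $\tilde E/W=U\oplus V$ is trivial. When $Z=X$, their exterior powers are trivial too.
\item The restriction $W|_H$ is the kernel complex of degree $e$ on $Z\cap H$ in $H\cong\PP^{n-1}$.
\end{itemize}

A \emph{mixed product} is a complex $G=P\otimes F$, where $P$ is a tensor product of factors $\ext^{p_i}Q_{Z_i,e_i}$ and $F$ is a tensor product of factors $\ext^{k_i}\tilde E_{Z_i,e_i}$, all of exterior type or all of tensor type. Sizes and degrees are defined as before. Replacing each $Q$ by $\bar Q$ gives a trivial complex $\bar P\supseteq P$.

As a graded bundle, $G$ is a direct sum of \emph{blocks}, according to how many copies of $U,V,W$ occur in each factor. Each factor contains at most one $V$, because $V$ is a line bundle in degree $0$ when $Z=X$. To a block we attach
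$$
\pi:=\#\{V\text{'s in }P\},\qquad m:=\#\{W\text{'s in }F\},\qquad c:=\#\{V\text{'s and }W\text{'s in }F\}.
$$
A component of the differential either preserves the block, or turns a $V$ into a $U$, or turns a $V$ into a $W$. In the last case it is divisible by $x$.

\subsection{Twisting the blocks}
Call an integer function $\theta$ on blocks \emph{admissible} if it depends only on $m$ and on which factors of $P$ contain a $V$, and it increases by at most $1$ when a $V$ turns into a $W$. Multiplying each block by $x^\theta$ then gives a subcomplex $G[\theta]$ of $G\otimes\OO(*H)$, where $\OO(*H)$ allows poles along $H$. Constants are admissible, with $G[t]\cong G(-t)$. So are minima and maxima of admissible functions, which correspond to sums and intersections. If $\psi(m)$ has increments in $\{0,1\}$, then $\psi(m)-\pi$ is admissible, and
\begin{equation}\label{closed}
G[\psi(m)-\pi]=\bar P\otimes F[\psi].
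\end{equation}

A \emph{layer} of $G$ with indices $(\pi,m,t)$ is a complex on $H$ of the form
$$
V_1|_H\otimes\cdots\otimes V_\pi|_H\otimes J(-t).
$$
Here $V_1,\ldots,V_\pi$ come from distinct factors of $P$. The complex $J$ is a product on $H$ of size $|P|-\pi+m$, obtained by taking an exterior power of $W|_H$ from each factor of $G$.

\begin{lemma}\label{layers}
If $\theta\le\theta'$ are admissible, then $G[\theta]/G[\theta']$ has a finite filtration whose quotients are quasi-isomorphic to direct sums of layers, coming from blocks with $\theta\le t<\theta'$.
\end{lemma}

\begin{proof}
Filter by the subcomplexes $G[\max(\theta,\min(\theta',t))]$ for $t\in\ZZ$. The $t^{th}$ quotient is the sum of the blocks with $\theta\le t<\theta'$, restricted to $H$ and twisted by $\OO(-t)$. The components $V\to W$ vanish on it, being divisible by $x$. In each factor of $F$, the copies of $U$ and $V$ therefore assemble into an exterior power of $(\tilde E/W)|_H$, which is trivial. What remains is a layer.
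\end{proof}

A \emph{splitting} of $F=\bigotimes_i\ext^{k_i}\tilde E_{Z_i,e_i}$ of size $c$ is a pair
$$
P'=\bigotimes_i\ext^{c_i}Q_{Z_i,e_i},\qquad F'=\bigotimes_i\ext^{k_i-c_i}E_{Z_i,e_i-1},\qquad \sum_ic_i=c .
$$
We write $\pi'$ for the number of $V$'s in a block of $P'$.

\begin{lemma}\label{split}
Let $\theta=\theta(\pi,m)$ be admissible. The blocks with $c\le c_1$ span a subcomplex $G[\theta]^{\le c_1}$. The $c^{th}$ quotient of this filtration is the direct sum, over splittings of size $c$, of the complexes $(P\otimes P'\otimes F')[\theta(\pi,c-\pi')]$.
\end{lemma}

\begin{proof}
Only the components $V\to U$ change $c$, and they lower it. Without them $\tilde E$ is the direct sum of $U$ and $Q$. Finally, $m=c-\pi'$.
\end{proof}

The next lemma is a form of Green's bound \cite{Green2}.

\begin{lemma}\label{regular}
Every mixed product $G$ satisfies $H^q(G(b))=0$ for $q\ge1$ and $b\ge|G|-q$.
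\end{lemma}

\begin{proof}
In tensor type, we may replace each $Q$ by a kernel complex containing it as a summand. The sheaf $\ker(S_e\otimes\OO\to\OO_Z(e))$ is $1$-regular, so it has a resolution whose $j^{th}$ term is a sum of copies of $\OO(-1-j)$; see \cite[\S1.8]{PAG}. Hence $G$ has such a resolution with terms $\OO(-|G|-j)$, and the claim follows.

In exterior type, induct on $n$ and then on $|G|$. The cases $n=0$ and $|G|=0$ are clear. Suppose that $P$ has a factor $\ext^pQ$ with $p\ge1$, and replace it by its subcomplex $x\ext^p\bar Q$. The result is quasi-isomorphic to a sum of copies of $G_1(-1)$, where $G_1$ is a mixed product with $|G_1|<|G|$. The quotient is filtered by layers with $t=0$. Both have vanishing $H^q$ after twisting by $\OO(b)$, by induction.

If $|P|=0$, apply Lemma~\ref{split}. The splittings of positive size have just been treated, and the splitting of size $0$ is a product with smaller degrees. Repeating, we finish because $\MM_0=0$.
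\end{proof}

\subsection{Enlarging without losing cohomology}
The following proposition is the key step in both theorems.

\begin{prop}\label{key}
Let $G=P\otimes F$ be a mixed product. Let $\phi(m)\le\rho(m)$ be integer functions with increments in $\{0,1\}$, and put $\theta=\min(0,\phi(m)-\pi)$. Suppose that, after twisting by $\OO(b)$,
\begin{itemize}
\item[(i)] $H^{q-1}$ vanishes on the layers of $G$ with $\rho(m)-\pi\le t<0$;
\item[(ii)] $H^{q-1}$ vanishes on the layers of $F$ with $\phi(m)\le t<\rho(m)$;
\item[(iii)] $H^{q}$ vanishes on the layers of $G$ with $\phi(m)<\rho(m)$ and $0\le t<\rho(m)$.
\end{itemize}
Then $H^q(G(b))\to H^q(G[\theta](b))$ is injective.
\end{prop}

\begin{proof}
We suppress the twist. Put $\BB=G[\phi(m)-\pi]$ and $\BB_0=G[\rho(m)-\pi]$, so that $\BB_0\subseteq\BB$ and $G[\theta]=G+\BB$. It suffices to show that $H^{q-1}$ vanishes on $G[\theta]/G\cong\BB/(\BB\cap G)$. Consider
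$$
0\to\frac{\BB\cap G}{\BB_0\cap G}\to\frac{\BB}{\BB_0\cap G}\to\frac{\BB}{\BB\cap G}\to0 .
$$
The left term has no $H^q$, by (iii) and Lemma~\ref{layers}. The middle term is an extension of $\BB/\BB_0$ by $\BB_0/(\BB_0\cap G)$. The latter has no $H^{q-1}$ by (i). By \eqref{closed}, the former is $\bar P\otimes(F[\phi]/F[\rho])$. Since $\bar P$ is trivial, it has no $H^{q-1}$ by (ii).
\end{proof}

\section{Large twists and proof of Theorem~\ref{large}}\label{sec-large}

In this section all products have exterior type, and we omit $Z=X$ from the notation. We induct on $n$. The theorem is trivial for $q>n$. For $q=1$ it follows from Lemma~\ref{regular}, since $g_1(a,d)=a_+$. So fix $q$ with $2\le q\le n$.

\subsection{Constants}
Choose $\kappa<\kappa_1<\kappa_2<\kappa_3<1$. Put $\gamma=\kappa_2-\kappa_1$, and take $\delta$ from Lemma~\ref{g}(c). Choose integers $L,B\geq 1$ with
$$
\kappa(1+r/L)\le\kappa_1,\qquad \gamma B\ge r',\qquad\text{where } r':=r(L+2).
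$$
Let $C'\geq 0$ be a constant given by the theorem for $(n-1,r',\kappa_3)$. Write
$$
d':=d-L-1,\qquad D:=\frac{d^{\,q-1}}{(q-1)!}.
$$
Choose $d_*$ so that every $d\ge d_*$ satisfies
$$
d'\ge2,\qquad \kappa_3(d'/d)^q\ge\kappa_2,\qquad (1+\delta)(d'/d)^q\ge1,\qquad \kappa_1D\ge1,
$$
and $g_{q-1}(a,d)\ge a$ for all $a\ge0$. Finally, let $C$ be an integer with
$$
C\ge C'+r'+B\qquad\text{and}\qquad C\ge r'\dim S_{d_*+r}.
$$

Suppose that $d\ge d_*$, and let $J$ be a product on $H$ with at most $r'$ factors and degrees in $[d',d+r]$. By induction, for $i\in\{q-1,q\}$,
\begin{equation}\label{onH}
H^i(J(\tau))=0\qquad\text{if}\qquad |J|<\kappa_3\,g_i(\tau-C',d').
\end{equation}
By Lemma~\ref{g}(b), this applies whenever $|J|<\kappa_2\,g_i(\tau-C',d)$.

\subsection{States}
We prove a stronger statement, which allows up to $L$ consecutive degrees to contribute factors to $P$.

\begin{definition}
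A \emph{state} of type $(d,\ell,b)$, where $0\le\ell\le L$ and $\ell<d$, is a mixed product $G=P\otimes F$ with
$$
P=\bigotimes_{i=1}^r\ \bigotimes_{j=0}^{\ell-1}\ext^{p_{ij}}Q_{d_i-j},\qquad
F=\bigotimes_{i=1}^r\ext^{k_i}\tilde E_{d_i-\ell},\qquad d\le d_i\le d+r,
$$
subject to two conditions. With $a:=b-C$, $h:=g_{q-1}(a,d)/D$ and $s:=\lfloor h\rfloor+1$, they are
\begin{itemize}
\item[(S1)] $|G|<\kappa\,g_q(a,d)$;
\item[(S2)] $|P|\ge\kappa_1D\,\big((\ell-1)s+h\big)$ if $\ell\ge1$.
\end{itemize}
\end{definition}

Note that (S1) forces $a>0$. Theorem~\ref{large} is the case $\ell=0$ of the next proposition.

\begin{prop}\label{states}
Every state $G$ of type $(d,\ell,b)$ satisfies $H^q(G(b))=0$.
\end{prop}

\begin{proof}
Induct on $d-\ell$. If $d<d_*$, then either $G$ is acyclic or $|G|\le r'\dim S_{d_*+r}\le b$, and Lemma~\ref{regular} applies. So assume $d\ge d_*$.

All of the layers below involve products $J$ to which \eqref{onH} applies, with $|J|\le|G|$. Since $b-r'-C'\ge a$, condition (S1) gives:
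\begin{equation}\label{shrink}
H^q\text{ vanishes on each of these layers with }t\le r'\text{, after twisting by }\OO(b).
\end{equation}

\medskip\noindent{\sf Step 1: enlarging $G$.}
Put $c_0=\lceil\kappa_2\,g_{q-1}(a+B,d)\rceil$, and define
\begin{align*}
\rho(m)&=\min\Big(r\ell,\ \Big\lfloor\frac{|P|+m}{\kappa_1D}-h\Big\rfloor_+\Big),\\
\phi(m)&=\rho(\max(m,c_0))-(c_0-m)_+ .
\end{align*}
Since $\kappa_1D\ge1$, both functions have increments in $\{0,1\}$. Also $\phi\le\rho$, with equality for $m\ge c_0$. We check the hypotheses of Proposition~\ref{key}.

In (i) we have $\rho(m)<\pi\le r\ell$, so $|P|+m<\kappa_1D(h+\pi)$. The twisted layer is $J(\tau)$ with $|J|\le|P|+m$ and $\tau\ge b+\pi d'$. By Lemma~\ref{g}(a),(b),
$$
\kappa_3\,g_{q-1}(a+\pi d',d')\ge\kappa_3(d'/d)^{q-1}D(h+\pi)>|J|,
$$
so \eqref{onH} applies. In (ii) we have $m<c_0$ and $t<r'$. The twisted layer is $J(\tau)$ with $|J|=m<\kappa_2\,g_{q-1}(a+B,d)$ and $\tau-C'\ge a+B$, so \eqref{onH} applies again. Hypothesis (iii) follows from \eqref{shrink}.

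By Proposition~\ref{key} and Lemma~\ref{split}, it now suffices to show that $H^q(G'(b))=0$ for every splitting $(P',F')$ of $F$. Here $c=|P'|$ and
$$
G':=(P\otimes P'\otimes F')\big[\min(0,\phi(c-\pi')-\pi)\big].
$$

\medskip\noindent{\sf Step 2: three subcomplexes of $G'$.}
Let $y$ be any integer with $\phi(c)\le y\le r\ell$. Since $\phi$ is nondecreasing and $\pi'\le r$, the complex $G'$ contains the subcomplexes given by the functions $0$, $\ y-\pi$ and $y+r-\pi-\pi'$. These are
$$
P\otimes P'\otimes F',\qquad \bar P\otimes P'\otimes F'(-y),\qquad \bar P\otimes\bar P'\otimes F'(-y-r).
$$
By Lemma~\ref{layers}, each quotient is filtered by layers with $t\le r'$, so \eqref{shrink} applies to it. It is therefore enough to show that, for some $y$, one of the following is a state:
\begin{itemize}
\item[(A)] $P\otimes P'\otimes F'$, of type $(d,\ \ell+1,\ b)$;
\item[(B)] $P'\otimes F'$, of type $(d-\ell,\ 1,\ b-y)$;
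\item[(C)] $F'$, of type $(d-\ell-1,\ 0,\ b-y-r)$.
\end{itemize}
Indeed, in each case the quantity $d-\ell$ has dropped by one.

\medskip\noindent{\sf Step 3: finding a state.}
We use the following consequence of Lemma~\ref{g}(d) and monotonicity. For integers $\rho_1,\ldots,\rho_j\ge0$ with $j\le L+1$,
\begin{equation}\label{pascal}
g_q(a,d)-g_q\Big(a-\sum_i\rho_i,\ d-j\Big)\le D\sum_{i=1}^j\max(h,\rho_i).
\end{equation}

\smallskip\noindent{\sf Case 1:} $c<\kappa_1Dh$.
Then $c_0-c\ge\gamma\,g_{q-1}(a+B,d)\ge\gamma a+r'$. Hence $y:=\phi(c)$ satisfies $y+r\le-\gamma a$. By Lemma~\ref{g}(b),(c),
$$
g_q(a-y-r,\ d-\ell-1)\ge(d'/d)^q(1+\delta)\,g_q(a,d)\ge g_q(a,d),
$$
so (C) is a state.

\smallskip
In the remaining cases $c\ge\kappa_1Dh$, and we take $y:=\rho(c)$.

\smallskip\noindent{\sf Case 2:} $y<\ell s$.
Then $\ell\ge1$, and we can write $y=\rho_1+\cdots+\rho_\ell$ with $0\le\rho_1\le s-1\le h$ and $0\le\rho_i\le s$ for all $i$. By \eqref{pascal} and (S2),
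$$
\kappa\big(g_q(a,d)-g_q(a-y,d-\ell)\big)\le\kappa D\big(h+(\ell-1)s\big)\le|P|.
$$
Thus (B) satisfies (S1). It satisfies (S2) because $c\ge\kappa_1g_{q-1}(a,d)\ge\kappa_1g_{q-1}(a-y,d-\ell)$.

\smallskip
In the last two cases $y\ge\ell s$, and
\begin{equation}\label{supply}
|P|+c\ge\kappa_1D(y+h).
\end{equation}
For $y\ge1$ this follows from the definition of $\rho$, and for $y=0$ from our assumption on $c$.

\smallskip\noindent{\sf Case 3:} $y\ge\ell s$ and $\ell<L$.
Then (A) is a state: (S1) is unchanged, and \eqref{supply} gives (S2).

\smallskip\noindent{\sf Case 4:} $y\ge\ell s$ and $\ell=L$.
Write $y=\rho_1+\cdots+\rho_L$ with all $\rho_i\ge s>h$, and put $\rho_{L+1}=r$. Since $y\ge L$, inequalities \eqref{pascal} and \eqref{supply} give
$$
\kappa\big(g_q(a,d)-g_q(a-y-r,d-L-1)\big)\le\kappa D(y+h+r)\le\kappa(1+r/L)\,D(y+h)\le|P|+c .
$$
Thus (C) is a state.
\end{proof}

\section{Small twists and proof of Theorem~\ref{small}}\label{sec-small}

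The constant $C$ above comes from the passage to smaller subcomplexes in Step 2, and for bounded $b$ we cannot afford it. Instead, when a splitting is large, we regard its factors $Q$ as kernel complexes on smaller subspaces and change the hyperplane. This can happen only a limited number of times.

In this section all products have tensor type. We may assume that $\kk$ is infinite. The following is a stronger form of Theorem~\ref{small}.

\begin{thm}\label{small-general}
Fix $n\ge0$ and $0<\kappa<1$. There is $\eta>0$ such that, for all $q\ge1$ and integers $1\le a\le\eta d$, every product $F$ of tensor type with degrees at least $d$ and $|F|\le\kappa\,a\,d^{q-1}/(q-1)!$ satisfies $H^q(F(b))=0$ for all $b\ge a-q-1$.
\end{thm}

\subsection{One step}

\begin{lemma}\label{step}
Let $G=P\otimes F$ be a mixed product with degrees at least $e\geq 1$. Let $0\le c_0\le\mu$ be integers with $|P|\le\mu$. Suppose that products $J$ on $H$ with degrees at least $e$ satisfy
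\begin{itemize}
\item[(a)] $H^{q-1}(J(\tau))=0$ for $|J|<c_0$ and $\tau\ge b+1$;
\item[(b)] $H^{q-1+j}(J(\tau-j))=0$ for $|J|<2\mu$, $\tau\ge b+e$ and $j\ge0$.
\end{itemize}
If $H^q(G(b))\ne0$, then $F$ has a splitting $(P',F')$ of some size $c$ for which one of the following holds:
\begin{itemize}
\item[(1)] $c>\mu$ and $H^q(P\otimes P'\otimes F'(b))\ne0$;
\item[(2)] $c_0\le c\le\mu$ and $H^q(P'\otimes F'(b))\ne0$;
\item[(3)] $c<c_0$ and $H^q(F'(b+c_0-c))\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
We apply Proposition~\ref{key} with $\rho(m)=(m-\mu)_+$ and $\phi(m)=\rho(m)-(c_0-m)_+$. In hypothesis (i) we have $\pi\ge1$ and $m<\mu+\pi$, so $|J|<2\mu$. The complex $V_1\otimes\cdots\otimes V_\pi(b-t)$ has in degree $-j$ a sum of copies of $\OO(\tau-j)$, where $\tau\ge b+e$. So (i) follows from (b). In (ii) we have $m<c_0$ and $t<0$, so it follows from (a). Hypothesis (iii) is vacuous, since $\phi(m)<\rho(m)$ implies $\rho(m)=0$.

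Suppress the twist, and take $0\ne\xi\in H^q(G)$. Its image in $H^q(G[\theta])$ is nonzero. If $\xi$ has nonzero image in $H^q(G/G^{\le\mu})$, then Lemma~\ref{split} gives (1). Otherwise $\xi$ lifts to $G^{\le\mu}$. On blocks with $c\le\mu$ we have $\theta=\phi(m)-\pi\le-\pi$, so
$$
G^{\le\mu}\subseteq G[-\pi]^{\le\mu}\subseteq G[\theta].
$$
Let $\xi'$ be the resulting class on $G[-\pi]^{\le\mu}=\bar P\otimes F^{\le\mu}$. If $\xi'$ has nonzero image on $\bar P\otimes(F^{\le\mu}/F^{\le c_0-1})$, we obtain (2).

Otherwise $\xi'$ lifts to $G[-\pi]^{\le c_0-1}\subseteq G[\theta]^{\le c_0-1}$. Its image in $H^q(G[\theta])$ is nonzero, so $H^q(G[\theta]^{\le c_0-1})\ne0$. For $c<c_0$ we have $\theta(\pi,c-\pi')=c-c_0-\pi-\pi'$. The pieces in Lemma~\ref{split} are therefore $\bar P\otimes\bar P'\otimes F'(c_0-c)$, and we obtain (3).
\end{proof}

\subsection{Proof of Theorem~\ref{small-general}}
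Induct on $n$. The case $q>n$ is trivial. The case $q=1$ follows from Lemma~\ref{regular}, as then $|F|\le a-1$. So fix $2\le q\le n$.

\medskip\noindent{\sf Constants.}
Choose $\kappa<\kappa_1<1$, and let $\eta_1\le1$ be given by the theorem for $(n-1,\kappa_1)$. Choose $0<\epsilon<1/2$ and an integer $A$ with
$$
\kappa_2:=\kappa_1\big(1-(2\epsilon)^{q-1}\big)-(q-1)\epsilon>\kappa,\qquad A\ge\frac{6}{\kappa_1\epsilon^{q-1}}.
$$
Put $d_1=\lceil\epsilon d\rceil$ and $a_1=\lfloor\eta_1d_1\rfloor$. There is $\gamma>0$ such that, for all large $d$, the integer $\mu:=\lfloor\gamma d^{q-1}\rfloor$ satisfies
\begin{equation}\label{mu}
2\mu\le\kappa_1\,a_1\,\frac{d_1^{\,i-1}}{(i-1)!}\qquad\text{for } q-1\le i\le n-1.
\end{equation}
Let $k:=|F|$. The inequalities $1\le a\le\eta d$ force $d\ge1/\eta$ and $k\le\eta d^q$. So for $\eta$ small enough, \eqref{mu} holds, and
\begin{gather*}
Aa\le\eta_1d_1,\qquad Aa\,d^{q-2}+1\le\mu,\qquad \frac{2(n+1)k}{\mu}\le\frac{\epsilon d}{2},\\
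\epsilon d\ge6,\qquad (\kappa_2-\kappa)\frac{d^{q-1}}{(q-1)!}\ge A .
\end{gather*}

\medskip\noindent{\sf The process.}
Suppose that $H^q(F(b))\ne0$ with $b\ge a-q-1$. We construct mixed products $G_u=P_u\otimes F_u$ and integers $b=b_0\le b_1\le\cdots$ such that $G_u$ has degrees at least $d-u$, and
$$
|G_u|\le k,\qquad |P_u|\le\mu,\qquad H^q(G_u(b_u))\ne0 .
$$
Start from $G_0=F$. Discard its factors with $Z=\varnothing$, which are trivial, and choose a general hyperplane.

For $u<(1-\epsilon)d$, set
$$
\alpha_u=\begin{cases}a&\text{if }u<(1-2\epsilon)d,\\ Aa&\text{otherwise,}\end{cases}
\qquad
\lambda_u=\Big\lfloor\kappa_1\alpha_u\frac{(d-u)^{q-2}}{(q-2)!}\Big\rfloor+1\le\mu .
$$
We will verify below that $b_u\ge\alpha_u-q-1$. Granting this, apply Lemma~\ref{step} to $G_u(b_u)$ with $e=d-u\ge d_1$ and $c_0=\lambda_u$. Its hypothesis (a) is the theorem on $H$ for the parameters $(\alpha_u,d-u)$. Its hypothesis (b) is the theorem on $H$ for $(a_1,d_1)$, by \eqref{mu} and the inequality $b_u+e\ge a_1-q$. We obtain a splitting of some size $c_u$, and proceed according to the outcome.

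In outcome (2), put $G_{u+1}=P'\otimes F'$ and $b_{u+1}=b_u$. In outcome (3), put $G_{u+1}=F'$ and $b_{u+1}=b_u+\lambda_u-c_u$. In both we keep the hyperplane.

In outcome (1), take $P_u\otimes P'\otimes F'$ and replace every $Q_{Z,e}$ by $E_{Z\cap H,e}$, which contains it as a summand. Discard the factors on the empty subspace, call the result $G_{u+1}=F_{u+1}$, and put $b_{u+1}=b_u$. Then choose a new general hyperplane.

\medskip\noindent{\sf Counting.}
Each outcome (1) lowers $\dim Z$ in more than $\mu$ of the original $k$ factors, and a factor can undergo this at most $n+1$ times. So outcome (1) occurs at most $(n+1)k/\mu$ times.

In a stretch of consecutive steps, call a step \emph{good} if neither it nor the next step of the stretch has outcome (1). At most $\epsilon d/2$ steps are not good. The factors placed in $P'$ at a good step never return to $F$ during the stretch, so the sum of the $c_u$ over its good steps is at most $k$. At a good step $b_{u+1}-b_u\ge\lambda_u-c_u$, and $b_u$ never decreases. Hence over the stretch
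\begin{equation}\label{gain}
b_u\text{ increases by at least }\ \sum_{u\text{ good}}\lambda_u-k .
\end{equation}

Consider first the stretch $u<(1-2\epsilon)d$. Here $b_u\ge a-q-1=\alpha_u-q-1$, as required. Comparing the sum with an integral gives
$$
\sum_{u\text{ good}}\lambda_u\ \ge\ \kappa_1a\big(1-(2\epsilon)^{q-1}\big)\frac{d^{q-1}}{(q-1)!}-\frac{\epsilon d}{2}\cdot\frac{a\,d^{q-2}}{(q-2)!}\ \ge\ \kappa_2\,a\,\frac{d^{q-1}}{(q-1)!}.
$$
By \eqref{gain}, $b_u$ increases by at least $(\kappa_2-\kappa)\,a\,d^{q-1}/(q-1)!\ge Aa$. So $b_u\ge Aa-q-1$ from then on, again as required.

The stretch $(1-2\epsilon)d\le u<(1-\epsilon)d$ contains at least $\epsilon d/2-1\ge\epsilon d/3$ good steps. There
$$
\sum_{u\text{ good}}\lambda_u\ \ge\ \frac{\epsilon d}{3}\cdot\kappa_1Aa\,\frac{(\epsilon d)^{q-2}}{(q-2)!}\ \ge\ 2k .
$$
By \eqref{gain}, the process ends with $b_u\ge k-q$. This contradicts Lemma~\ref{regular}. \qed

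\section{Betti tables and proof of Theorem~\ref{main}}\label{sec-main}

\begin{proof}[Proof of Theorem~\ref{main}]
First let $\kk$ be a field. We prove the first inequality in the larger range $-q\le b\le d-q-1$. It is vacuous for $q=0$. For $q=1$ we have $\ell_1(b,d)=b+1$, and $K_{p,1}(b;d)=0$ for $p\le b$ by \eqref{inject} and Lemma~\ref{regular}.

Let $2\le q\le n$, and put $a=b+q+1$, so that $1\le a\le d$. Then
$$
d\ \le\ \ell_q(b,d)+q=\sum_{j=0}^{a-1}\binom{d-j+q-1}{q-1}\ \le\ \int_0^a\frac{(d+q-z)^{q-1}}{(q-1)!}\,dz=g_q(a,d+q).
$$
So if $d$ is large and $p<(1-\epsilon)\ell_q(b,d)$, then
\begin{equation}\label{size}
p+q<(1-\epsilon/2)\,g_q(a,d+q).
\end{equation}
Choose $\lambda>1$ with $\kappa:=(1-\epsilon/2)\lambda^q<1$, and assume $d+q\le\lambda d$. Let $C$ be given by Theorem~\ref{large} for $r=1$. Choose $C_1$ so that $a\le\lambda(b-C)$ whenever $b\ge C_1$.

If $b\ge C_1$, then \eqref{size} and homogeneity give $p+q<\kappa\,g_q(b-C,d)$. Thus $K_{p,q}(b;d)=0$ by \eqref{inject} and Theorem~\ref{large}, in every characteristic.

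If $b<C_1$, then \eqref{size} gives $p+q\le\kappa\,a\,d^{q-1}/(q-1)!$, and $a\le\eta d$ once $d$ is large. Theorem~\ref{small} shows that $H^q(\MM_d^{\otimes(p+q)}(b))=0$. In characteristic zero $\ext^{p+q}\MM_d$ is a direct summand of $\MM_d^{\otimes(p+q)}$, so again $K_{p,q}(b;d)=0$.

The second inequality follows from the first by \eqref{duality}. Indeed, if $0\le b\le d-q-1$, then $q'=n-q$ and $b'=d-n-1-b$ satisfy $-q'\le b'\le d-q'-1$. This proves (i). It also proves (ii) for fields, with $C_0=C_1+n+1$ and $C_1$ chosen to work for all $q$.

None of the constants depends on the field, and \eqref{koszul} is obtained by base change from a complex of finitely generated free abelian groups. Suppose that such a complex is exact at a given spot over every field. By the universal coefficient theorem, its integral homology is zero there and torsion-free at the next spot. So it is exact there over every commutative ring. This completes (ii).
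\end{proof}

\begin{proof}[Proof of Corollary~\ref{modules}]
We reduce to free modules, as in \cite{Raicu}. Tensor the minimal $S$-free resolution of $M$ with the Koszul complex on $S_d$. The resulting spectral sequence shows that $K_{p,q}(M;d)=0$ provided $K_{p-i,q}(id-j;d)=0$ for each summand $S(-j)$ of the $i^{th}$ free module. For $i=0$ we have $-j\ge-t$ by hypothesis. For $i\ge1$ we have $id-j\ge-t$ once $d$ is large. So all these groups vanish in the stated range, by \eqref{inject} and Theorem~\ref{small} with $a=q+1-t$.
\end{proof}

\begin{remark}
We have not proved the exact form of the conjecture. Theorem~\ref{main} leaves a window of relative width $o(1)$ at each end of a row, and we give no explicit rate. In part (i), characteristic zero is used only to split an exterior power off a tensor power. We do not know whether the restrictions on $b$ in part (ii) are necessary.
\end{remark}

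\end{document}
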